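\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\renewenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\Box$\vspace{2ex}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tr}{Tr}
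\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title{The exact second moment of the size of the $2$-class group\\ of monogenized cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine unconditionally the mean square of the size of the $2$-torsion in the class groups of monogenized cubic fields ordered by height. It equals $3$ for totally real fields, $6$ for complex fields, and $9$ for the narrow class groups of totally real fields, in each case with a power-saving error term. Bhargava, Shankar, and Swaminathan had obtained these numbers as upper bounds. Our method also shows that the second moment of the size of the $2$-Selmer group of elliptic curves over $\Q$ is exactly $15$. The main new ingredient is a tail estimate, which we deduce from Hecke's theorem on the different.
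\end{abstract}

\section{Introduction}

Bhargava, Hanke, and Shankar~\cite{BHS} discovered that the $2$-torsion in the class group of a cubic field is larger on average when the ring of integers has a single generator. Bhargava, Shankar, and Swaminathan~\cite{BSS2} then bounded the second moment of its size from above. Their bounds are the expected values, but the matching lower bounds were conditional on a tail estimate. What was missing was a proof that polynomials which fail to be maximal at a large prime contribute little.

In this paper we determine these second moments unconditionally, with a power saving. We also show that they are unchanged by local conditions.

\subsection{Families of monogenized cubic fields}

A {\bf monogenized cubic field} is a pair $(K,\vartheta)$ with $\cO_K=\Z[\vartheta]$, taken up to isomorphism and translation of $\vartheta$ by integers. (In~\cite{BSS2}, $\vartheta$ is also identified with $-\vartheta$, which changes no average.) If $f=x^3+f_1x^2+f_2x+f_3$ is the minimal polynomial of $\vartheta$, then the pair is determined by
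\[
I=f_1^2-3f_2,\qquad J=-2f_1^3+9f_1f_2-27f_3.
\]
Its discriminant is $\Delta=(4I^3-J^2)/27$ and its {\bf height} is $H=\max\{|I|^3,J^2/4\}$.

For each prime $p$, let $\Sigma_p$ be a nonempty, translation-invariant, open and closed subset of the set of monic cubics $f$ over $\Z_p$ for which $\Z_p[x]/(f)$ is a maximal order. The collection $\Sigma=(\Sigma_p)_p$ is {\bf large} if, for all but finitely many $p$, the set $\Sigma_p$ contains every $f$ with $p^2\nmid\Delta$. We call it {\bf standard} if, for all but finitely many $p$, the set $\Sigma_p$ consists either of all maximal $f$ or of all $f$ with $p^2\nmid\Delta$. Let $F_\Sigma^\pm(X)$ be the set of monogenized $S_3$-cubic fields with $\pm\Delta>0$, $H<X$, and $f\in\Sigma_p$ for all $p$. We write
\[
h(K)=\#\Cl(K)[2],\qquad h^+(K)=\#\Cl^+(K)[2].
\]

\subsection{Main results}

The first moments are known.

\begin{theorem}[{\cite[Theorem 7]{BHS}}]\label{thm-first}
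Let $\Sigma$ be large. As $X\to\infty$, the averages of $h$ and $h^+$ over $F^+_\Sigma(X)$ tend to $3/2$ and $5/2$, and the average of $h$ over $F^-_\Sigma(X)$ tends to $2$.
\end{theorem}

Our main result is the following. The upper bounds in (a), (b), and (c) are~\cite[Theorem 1.2]{BSS2}; our proof does not use them.

\begin{theorem}\label{thm-main}
Let $\Sigma$ be large. As $X\to\infty$:
\begin{itemize}
\item[{\rm(a)}] The average of $h(K)^2$ over $F^+_\Sigma(X)$ tends to $3$;
\item[{\rm(b)}] The average of $h(K)^2$ over $F^-_\Sigma(X)$ tends to $6$;
\item[{\rm(c)}] The average of $h^+(K)^2$ over $F^+_\Sigma(X)$ tends to $9$; and
\item[{\rm(d)}] The average of $h(K)h^+(K)$ over $F^+_\Sigma(X)$ tends to $5$.
\end{itemize}
There is an absolute constant $\delta>0$ such that, if $\Sigma$ is standard, each average differs from its limit by $O_\Sigma(X^{-\delta})$. This applies in particular to the family of all monogenized $S_3$-cubic fields.
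\end{theorem}

The argument also supplies the lower bound that matches the upper bound of~\cite[Theorem 1.1]{BSS1}.

\begin{theorem}\label{thm-selmer}
When elliptic curves $E/\Q$ are ordered by height, the average of $\#\Sel_2(E)^2$ exists and is equal to $15$.
\end{theorem}

\subsection{Comparison to heuristics and earlier work}

Theorem~\ref{thm-main}(a) and (b) confirm the second moments predicted by Siad and Venkatesh, as reported in~\cite[\S1.3]{BSS2}. Theorem~\ref{thm-selmer} is the case $p=m=2$ of the conjecture of Poonen and Rains~\cite[Conjecture 1.1(c)]{PR}. Both sets of heuristics predict every moment. We do not reach the third moment, and the full distributions remain open. A power saving for the first moment follows from work of Shankar and Taniguchi~\cite{ST}, who also found a secondary term. Our proof recovers a power saving there, but no secondary term.

Our starting point is taken from~\cite{BSS1,Swa}, where pairs of classes are parametrized by symmetric $4\times4$ matrices having rank at most one modulo the leading coefficient of a binary quartic form. The orbit and mass calculations follow the pattern of~\cite{BS,BG}. The strategy of trading a condition modulo $p^2$ for a codimension-two condition modulo $p$, to which Ekedahl's sieve~\cite{Ek} applies, goes back to Bhargava~\cite{Bgeo}. Hecke's theorem appears in class group statistics, for other purposes, in~\cite{Swa,SS}.

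\subsection{The idea of the proof}

A nontrivial quadratic character of $\Cl^+(K)$ corresponds to a binary quartic form $g$, and hence to a quartic field $L$ with cubic resolvent $K$. A second character is then essentially a quadratic character of $\Cl^+(L)$. The latter corresponds to a self-dual quadratic lattice with an action of the quartic ring $R_g$. We count these lattices as symmetric matrices, and sieve to those $g$ whose resolvent is maximal.

The difficulty comes from large primes $p$ at which $R_g$ is not maximal. This is a condition modulo $p^2$, and $p$ may be far larger than the matrix entries. We do not count the offending lattices directly. Instead we note that, for each $g$, their number is essentially at most $\#\Cl(L)[2]$. By Hecke's theorem, the different of $L$ is a square in $\Cl(L)$, so there are at least that many self-dual lattices stable under the \emph{maximal} order of $L$. For these new lattices, the matrix has a two-dimensional eigenspace modulo $p$, which is a condition of codimension two.

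The new lattices need not lie in the same rational orbits as the old ones, or even in the same quadratic space. We therefore prove a cusp estimate valid for all quadratic lattices of bounded determinant (\S\ref{sec-cusp}). We also prove a geometric sieve for the sparse set of matrices involved (\S\ref{sec-tail}).

\section{Quadratic lattices attached to binary quartic forms}\label{sec-models}

In this section, we fix notation for binary quartic forms (\S\ref{sec-forms}), introduce the lattices to be counted (\S\ref{sec-lattices}), and state the counting theorem from which our main results follow (\S\ref{sec-count}). Throughout, $Y=X^{1/6}$, and $S$ is a fixed finite set of primes containing $2$ and $3$. Implied constants may depend on $\eps$, on $S$, and on the local data of \S\ref{sec-count}.

\subsection{Binary quartic forms}\label{sec-forms}

Let $V$ be the space of forms $g=ax^4+bx^3y+cx^2y^2+dxy^3+ey^4$. The invariants $I,J,\Delta,H$ of $g$ are those of its {\bf resolvent}
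\[
f_g=x^3+cx^2+(bd-4ae)x+(ad^2+b^2e-4ace).
\]
There is a semialgebraic cone in $V(\R)\smallsetminus\{\Delta=0\}$ that meets each $\PGL_2(\Z)$-orbit once, and in which every $g$ with $H(g)<Y^6$ satisfies
\begin{equation}\label{eq-box}
a\ll Yt^{-4},\quad b\ll Yt^{-2},\quad c\ll Y,\quad d\ll Yt^2,\quad e\ll Yt^4
\end{equation}
for some $t\gg1$. Indeed, an $\mathrm O(2)$-invariant norm on the $\mathrm{SL}_2(\R)$-orbit of $g$ attains its minimum at a unique point of the upper half-plane, and this minimum is $O(H^{1/6})$ by~\cite[\S2.1]{BS}. We require the point to lie in Gauss's fundamental domain, and break ties lexicographically. Let $\cR$ be the part of this cone on which $g$ has a given number $r$ of pairs of nonreal roots and $a$ has a given sign. Put $\cR(Y)=\{g\in\cR:H(g)<Y^6\}$.

Suppose that $a\Delta\ne0$. Let $L=L_g$ be the algebra generated by a root $\theta$ of $g(x,1)$, and let $R_g$ be the order with basis
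\[
1,\qquad\zeta_1=a\theta,\qquad\zeta_2=a\theta^2+b\theta,\qquad\zeta_3=a\theta^3+b\theta^2+c\theta.
\]
Its discriminant is $\Delta(g)$. We say that $L$ is {\bf overramified} at $p$ if all ramification indices above $p$ are even. If $f_g$ is maximal at $p$, then $R_g$ is maximal at $p$ and the inertia group fixes a root of $g$; see~\cite{Heil} and~\cite[\S3.1]{Bq}. In particular, $L$ is then not overramified at $p$.

\subsection{Models}\label{sec-lattices}

For $\alpha\in L^\times$, equip $L$ with the form
\[
\langle x,y\rangle_\alpha=\Tr\big(\alpha xy/g'(\theta)\big),
\]
where $g'$ is the derivative of $g(x,1)$. Since $\Tr(\theta^j/g'(\theta))$ is $0$ for $j\le2$ and $1/a$ for $j=3$, the form $\langle\,,\rangle_1$ is split. Moreover, the $R_g$-module $M_0=R_g+\theta R_g$, with basis $1,\theta,\zeta_2,\zeta_3$, is self-dual for it. The determinant of $\langle\,,\rangle_\alpha$ is $N(\alpha)$ modulo squares. Every quadratic space with a self-adjoint operator having the characteristic polynomial of $a\theta$ arises from a unique class $\alpha\in L^\times/L^{\times2}$, and its automorphism group is $\mu_2(L)$.

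Adapting a term from~\cite{BSS1}, we call an integral $4\times4$ matrix {\bf special} at $a$ if $a^{k-1}$ divides all its $k\times k$ minors, for each $k$. This depends only on the matrix modulo $a$, and is preserved under multiplication by integral matrices.

\begin{lemma}\label{lem-special}
Let $g$ be integral over $\Z$ or $\Z_p$, and let $M\subset L$ be a lattice stable under $T=a\theta$. If $T$ is special on $M$, then $M$ is an $R_g$-module. If $M$ is an $\cO_L$-module, then $T$ is special.
\end{lemma}

\begin{proof}
We have $a\zeta_2=T^2-(\operatorname{tr}T)T$ and $a^2(\zeta_3+d)=-\operatorname{adj}T$. The entries of these matrices are combinations of $2\times2$ and $3\times3$ minors of $T$ respectively, which gives the first claim.

If $M$ is an $\cO_L$-module, the cokernel of $T$ on $M/aM$ has order equal to the norm of the ideal $(a,a\theta)$. By Gauss's lemma, this norm is $a^3$ times the content of $g$. So the elementary divisors $t_i$ of $T$ satisfy $a^3\mid\prod_i\gcd(t_i,a)$, and hence $a^{k-1}\mid t_1\cdots t_k$.
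\end{proof}

Let $g\in V(\Z)$ be irreducible. A {\bf model} of $g$ is a lattice $M\subset(L,\langle\,,\rangle_\alpha)$ on which the form is integral, with determinant dividing $\prod_{p\in S}p^4$, and on which $T=a\theta$ is integral and special. Models are taken up to isometries commuting with $T$, and their only automorphisms are $\pm1$. A model, or its class $\alpha$, is {\bf distinguished} if $\alpha\in\Q^\times L^{\times2}$.

Let $\mathfrak d$ be the different of $L$. For each $\alpha$ there is a largest fractional $\cO_L$-ideal $M_\alpha$ on which $\langle\,,\rangle_\alpha$ is integral. It is characterized by the property that $\alpha g'(\theta)^{-1}\mathfrak dM_\alpha^2$ is a squarefree integral ideal, and the norm of this ideal is the determinant of $M_\alpha$ up to sign. Thus $M_\alpha$ is a model if and only if $\alpha g'(\theta)^{-1}\mathfrak d$ has even valuation outside $S$. We call such models {\bf maximal}, and use the same terms over $\Z_p$. If $R_g$ is maximal at $p$, then comparison with $M_0$ shows that $M_\alpha$ is self-dual at $p$ exactly when $\alpha$ is a unit times a square at $p$.

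Let $L(S,2)\subset L^\times/L^{\times2}$ be the group of classes with even valuation at all primes not above $S$.

\begin{lemma}\label{lem-hecke}
Let $g\in V(\Z)$ be irreducible.
\begin{itemize}
\item[{\rm(a)}] There are exactly $\#L(S,2)$ maximal models of $g$. If $L$ is not overramified at any prime outside $S$, then at least half of them are not distinguished.
\item[{\rm(b)}] The number of models of $g$ that are maximal at the primes in $S$, and locally free over $R_g$ at all other primes, is $O(|\Delta(g)|^\eps\,\#L(S,2))$.
\end{itemize}
\end{lemma}

\begin{proof}
Hecke's theorem~\cite[Theorem 176]{Hecke} states that the class of $\mathfrak d$ is a square in $\Cl(L)$. So a maximal model exists, and the classes of the maximal models form a coset of $L(S,2)$. If $L$ is not overramified outside $S$, two distinguished classes in this coset differ by an element of $\Q(S,2)$, a group of order $2^{|S|+1}$. On the other hand, the $S$-units of $L$ give $\#L(S,2)\ge2^{|S|+2}$. This proves (a).

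For (b), let $p\notin S$ and write $R_p=R_g\otimes\Z_p$ and $M\otimes\Z_p=xR_p$. Self-duality says that $\alpha x^2/g'(\theta)$ generates the trace dual of $R_p$. This determines $\alpha x^2$ modulo $R_p^\times$, so the possible classes $\alpha$ lie in one coset of $L(S,2)$. Given $\alpha$, the lattice is determined at the primes in $S$ and at the primes where $R_g$ is maximal. At each other prime, the choices for $x$ form a torsor under the $2$-torsion of $(\cO_L\otimes\Z_p)^\times/R_p^\times$. This group has boundedly many generators, so there are $O(1)$ choices for each $p\mid\Delta(g)$.
\end{proof}

\subsection{A result on averages over binary quartic forms}\label{sec-count}

Suppose that for each prime $p$ we are given a function $\phi_p\colon V(\Z_p)\to[0,1]$. Suppose also that for each $g$ in its support with $a\neq0$ we are given a set $\cA_p(g)\subset L_g^\times/L_g^{\times2}$.

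Let $A$ be an integral symmetric matrix with determinant dividing $\prod_{p\in S}p^4$, and let $a\ne0$. To a symmetric matrix $B$ we attach the self-adjoint operator $T=A^{-1}B$ and the form $g$ with
\[
g(x,1)=a^{-3}\det(ax-T).
\]
For $B\in\Sym_4(\Z_p)$, put $\psi_p(B)=\phi_p(g)$ if $g$ is integral and $(\Z_p^4,A,T)$ is the maximal lattice of a class in $\cA_p(g)$. Put $\psi_p(B)=0$ otherwise. We call the data {\bf acceptable} if the following conditions hold.
\begin{itemize}
\item[(A1)] For $p\notin S$, the function $\phi_p$ is the indicator either of the set where $f_g$ is maximal or of the set where $p^2\nmid\Delta$. The set $\cA_p(g)$ consists of the unit classes of square norm.
\item[(A2)] For $p\in S$, the function $\phi_p$ is locally constant and vanishes where $\Delta=0$. The form $\langle\,,\rangle_\alpha$ is split for each $\alpha\in\cA_p(g)$, and the {\bf local mass} $\cM_p=2\,\#\cA_p(g)/\#\mu_2(L_g)$ does not depend on $g$.
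\item[(A3)] For $p\in S$ and each $A$, there is a constant $C$ such that $\psi_p$ is periodic modulo $p^Ca^3$ for all integers $a\neq0$.
\end{itemize}
For $p\notin S$ and $g$ in the support of $\phi_p$, some ramification index is odd, so exactly half of the unit classes have square norm. Thus $\cM_p=1$. If moreover $A$ is split, Lemma~\ref{lem-special} shows that $\psi_p(B)$ is $\phi_p(g)$ for special $B$, and is $0$ otherwise.

A {\bf sign pattern} $s$ assigns a sign to each real root of $g$, the roots being listed in increasing order. It is {\bf split} if $\langle\,,\rangle_\alpha$ has signature $(2,2)$ for $\alpha$ with these signs. The signs of $g'$ alternate, so there are $6$, $2$, and $1$ split patterns for $r=0$, $1$, and $2$. Constant patterns are split. Let $n_s(g)$ be the number of non-distinguished $\alpha\in L^\times/L^{\times2}$ that have sign pattern $s$ and lie in $\cA_p(g)$ for every $p$. Put $\phi=\prod_p\phi_p$ and $\nu=\prod_p\int_{V(\Z_p)}\phi_p$.

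\begin{theorem}\label{thm-quartic}
There is an absolute constant $\delta>0$ such that, for all acceptable data and every split pattern $s$,
\begin{align}
\sum_g\phi(g)&=\nu\Vol(\cR(Y))+O(Y^{5-\delta}),\label{eq-one}\\
\sum_g\phi(g)n_s(g)&=2^{r-2}\Big(\prod_{p\in S}\cM_p\Big)\nu\Vol(\cR(Y))+O(Y^{5-\delta}).\label{eq-two}
\end{align}
The sums are over the forms $g\in\cR(Y)\cap V(\Z)$ with Galois group $S_4$.
\end{theorem}

The proof occupies \S\S\ref{sec-cusp}--\ref{sec-proof}.

\section{Counting models in the cusp}\label{sec-cusp}

In this section, we estimate some local volumes (\S\ref{sec-vol}), and use them to bound the number of models that have a short vector or a small leading coefficient (\S\ref{sec-red}). We write $B_0$ for the upper left $2\times2$ block of a symmetric matrix $B$.

\subsection{Local volumes}\label{sec-vol}

Let $F$ be $\R$ or $\Q_p$. Let $0<u\ll1$ in the first case, and let $u=p^{-j}\le1$ in the second. Put $\ell=(1+|\log u|)^4$ or $\ell=(1+j)^4$ accordingly. Let $\Omega(u)$ be the set of $B\in\Sym_4(F)$ whose $k\times k$ minors are $O(u^{k-1})$ for each $k$. For $F=\Q_p$ the implied constant is $1$, so that $\Omega(|a|_p)$ is the set of special matrices.

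Expanding minors shows that $\Omega(u)$ is stable under $B\mapsto\gamma B\gamma^t$ for bounded $\gamma$, and under the addition of matrices of size $O(u)$. Over $\R$ this requires enlarging the implied constant, which we do without comment.

\begin{lemma}\label{lem-vol}
With implied constants independent of $p$, we have $\Vol(\Omega(u))\ll u^6\ell$. The $7$-dimensional volume $\omega(B_0)$ of the slice of $\Omega(u)$ with a given block $B_0$ satisfies
\[
\omega(B_0)\ll u^5\ell/\rho,\qquad\text{where }\rho=\max\{\|B_0\|,u\}.
\]
\end{lemma}

\begin{proof}
We first prove the following bound, which implies the first claim:
\begin{equation}\label{eq-int}
\int_{\Omega(u)}\frac{dB}{\max\{\|B\|,u\}}\ll u^6\ell.
\end{equation}
After one of boundedly many integral changes of basis, the successive pivots $\pi_1,\dots,\pi_4$ in Gaussian elimination each dominate, up to a constant, the entries of the matrix that remains. Put $\sigma_k=\max\{|\pi_k|,u\}$. The products $\pi_1\cdots\pi_j$ are minors, so $\sigma_1\cdots\sigma_k\ll u^{k-1}$ for each $k$. Elimination preserves volume, so the set on which the $\sigma_k$ have given orders of magnitude has volume $O(\sigma_1^4\sigma_2^3\sigma_3^2\sigma_4)$. Its contribution to~\eqref{eq-int} is
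\[
\ll(\sigma_1\sigma_2)(\sigma_1\sigma_2\sigma_3)(\sigma_1\sigma_2\sigma_3\sigma_4)\ll u^6.
\]
There are $O(\ell)$ such sets, which proves~\eqref{eq-int}.

Next we show that
\begin{equation}\label{eq-small}
\Vol\{B\in\Omega(u):B_{11},B_{22}\ll\rho\}\ll\rho u^6\ell.
\end{equation}
Substitute $B=\gamma B'\gamma^t$, and average over $\gamma$ in $\GL_4(\Z_p)$ or in a fixed neighborhood of $1\in\GL_4(\R)$. The entry $B_{ii}$ is the value of $B'$ on the $i$th row of $\gamma$. In suitable coordinates, this is a quadratic polynomial in one variable with leading coefficient $\gg\|B'\|$. So it is $O(\rho)$ on a set of rows of measure $O((\rho/\|B'\|)^{1/2})$. Using both rows, the measure of the relevant $\gamma$ is $O(\rho/\max\{\|B'\|,u\})$. Thus~\eqref{eq-small} follows from~\eqref{eq-int}.

Finally, consider the blocks $\gamma B_0\gamma^t+E$, with $\gamma$ in $\GL_2(\Z_p)$ or in a fixed compact subset of $\GL_2(\R)$, and $\|E\|\le u$. They fill a set of volume $\gg\rho^2u$. Indeed, if $\rho>u$ we may assume that $|B_{11}|\asymp\rho$; then triangular $\gamma$ move $(B_{11},B_{12})$ over an area $\gg\rho^2$, and $E$ moves $B_{22}$. Each of these blocks has size $O(\rho)$, and its slice has volume $\gg\omega(B_0)$. Hence $\rho^2u\,\omega(B_0)\ll\rho u^6\ell$ by~\eqref{eq-small}.
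\end{proof}

Taking products over $p\mid a$, we find that the special matrices in $\Sym_4(\Z)$ have density $O(|a|^{-6+\eps})$. Among the matrices with a given block $B_0$, they have density $O(|a|^{-5+\eps}\gcd(a,B_0))$.

\subsection{Reduction theory}\label{sec-red}

Let $M$ be a model of $g\in\cR(Y)$. We give it the Euclidean norm
\[
|x|^2=\sum_{\sigma\colon L\to\C}\big|\sigma(\alpha x^2/g'(\theta))\big|,
\]
which is a majorant of the quadratic form. Let $\be_1,\dots,\be_4$ be a Minkowski-reduced basis, with lengths $\lambda_1\le\dots\le\lambda_4$. Put $A_{ij}=\langle\be_i,\be_j\rangle$ and $B_{ij}=\langle T\be_i,\be_j\rangle$, so that $B=AT$ is special. By a theorem of Siegel~\cite{Siegel}, only finitely many integral symmetric matrices of a given nonzero determinant have a Minkowski-reduced majorant. So $A$ lies in a fixed finite set.

We have $|A_{ij}|\le\lambda_i\lambda_j$. Since $A$ is integral and nonsingular, $\lambda_i\lambda_{5-i}\ge1$. Since $\prod\lambda_i\asymp1$, it follows that
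\[
\lambda_1\lambda_4\asymp\lambda_2\lambda_3\asymp1.
\]
With $t$ as in~\eqref{eq-box}, put
\[
Z=Yt^{-2},\qquad u=|a|t^4/Y,\qquad\widetilde B_{ij}=B_{ij}/(Z\lambda_i\lambda_j).
\]
The Mahler measure of $t^{-4}g(t^2x,1)$ is $O(Y)$, so the roots $\theta_j$ of $g$ satisfy $\prod_j\max\{1,|\theta_j|/t^2\}\ll1/u$. Hence any product of $k$ of the eigenvalues $a\theta_j$ of $T$ is $O(Z^ku^{k-1})$. The form, the norm, and $T$ are simultaneously diagonal over $\C$, so the Cauchy--Binet formula gives
\begin{equation}\label{eq-omega}
\widetilde B\in\Omega(u).
\end{equation}

\begin{proposition}\label{prop-cusp}
Consider the pairs $(g,M)$, where $g\in\cR(Y)\cap V(\Z)$ is irreducible with $|a|\le N$, and $M$ is a non-distinguished model of $g$ with $\lambda_1\le\lambda$. Their number is
\[
O\big(Y^{4+\eps}\big((NY)^{1/2}\lambda+Y^{1/2}\big)\big).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a bounded change of basis makes $\det B_0\ne0$.} Suppose first that $\lambda_2<1$. Then the plane $\Pi$ spanned by $\be_1,\be_2$ is isotropic. If $\det B_0=0$, some nonzero $x\in\Pi$ has $Tx\in\Pi^\perp=\Pi$. Then $\langle x,T^jx\rangle=0$ for $j\le2$, which forces $\alpha x^2\in\Q^\times$. This is excluded.

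Suppose next that $\lambda_2\ge1$, so that $\lambda_2\asymp\lambda_3\asymp1$. If $\lambda_1\lambda_3\ge1$, then all $\lambda_i\asymp1$, and the claim is clear because $B$ is nonsingular. Otherwise $\be_1^\perp$ is spanned by $\be_1,\be_2,\be_3$. The quadratic form $B_{11}B(x,x)-B(\be_1,x)^2$ on the span of $\be_2,\be_3$ is not identically zero. For if it were, then either $B_{11}\ne0$ and $B$ would have rank one on a hyperplane, or $B_{11}=0$ and $\be_1$ would be an eigenvector of $T$. Both are impossible, as $g$ is irreducible. So one of $\be_2,\be_3,\be_2+\be_3$ can serve as the second basis vector.

In every case, either all $\lambda_i\asymp1$ or $\langle\be_1,\be_1\rangle=\langle\be_1,\be_2\rangle=0$. Put $Q=Z\lambda_1\lambda_2$. We have $a\mid\det B_0$ and $0\neq\det B_0\ll uQ^2=|a|Y(\lambda_1\lambda_2)^2$. Therefore
\begin{equation}\label{eq-depth}
\lambda_1\lambda_2\gg Y^{-1/2},\qquad\lambda_2/\lambda_1\ll Y^{1/2}.
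\end{equation}
At the cost of a factor $Y^\eps$, we may thus fix $A$ and restrict $|a|$, $t$, and the $\lambda_i$ to dyadic ranges.

\smallskip
\emph{Step 2: each $(g,M)$ yields $\gg t^2/(\lambda_1\lambda_2)$ pairs $(a,B)$.} We may replace $B$ by $B+kaA$ for $|k|\le t^2+2$. This translates $\theta$ by $k$, preserves specialness and~\eqref{eq-omega}, and keeps $\det B_0\neq0$ for all but two values of $k$. Unless all $\lambda_i\asymp1$, we may also apply to the basis the isometries
\[
x\mapsto x+\langle x,\be_1\rangle y-\langle x,y\rangle\be_1-\tfrac12\langle y,y\rangle\langle x,\be_1\rangle\be_1,\qquad y=2j\be_2,\quad|j|\le(\lambda_1\lambda_2)^{-1}.
\]
These have bounded operator norm, and they preserve $M$ and $\Pi$. A resulting pair $(a,B)$ determines the orbit of $g$, hence $g$ and $k$. It then determines $M$, and also $j$ because $\Aut M=\{\pm1\}$.

\smallskip
\emph{Step 3: counting $B$ for given $a$ and $B_0$.} Let $\R^7$ act on the matrices with block $B_0$ by
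\[
B\mapsto\begin{pmatrix}1&0\\n&1\end{pmatrix}B\begin{pmatrix}1&n^t\\0&1\end{pmatrix}+a\begin{pmatrix}0&0\\0&E\end{pmatrix},\qquad n\in\mathrm{Mat}_2(\R),\quad E\in\Sym_2(\R).
\]
The action is simply transitive, with constant Jacobian $(\det B_0)^2|a|^3$. This is also the number of orbits of $\Z^7$ on the integral matrices, and $\Z^7$ preserves specialness. The unit cube in $\R^7$ preserves~\eqref{eq-omega}, because $\lambda_2\ll1\ll\lambda_3$ and $|a|/Z\ll u$. So the number of special $B$ satisfying~\eqref{eq-omega} is at most a constant times the volume of the real slice times the density of the special matrices.

Put $m=\gcd(a,B_0)$ and $\rho=\max\{\|\widetilde B_0\|,u\}$. By Lemma~\ref{lem-vol}, this number is
\[
\ll Y^\eps\cdot Z^7(\lambda_1\lambda_2)^{-3}u^5\rho^{-1}\cdot|a|^{-5}m\ll Y^{5+\eps}Q^{-3}\,m/\rho.
\]

\emph{Step 4: summing over $a$ and $B_0$.} Fix $m$ and a dyadic range for $\rho$. Since $a\mid\det B_0\neq0$, there are $O(Y^\eps)$ values of $a$ for each $B_0$. Note that $\rho Q/m\gg1$, because $m^2\le|\det B_0|\ll\rho^2Q^2$.

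If $B_{11}B_{22}\ne0$, choose $\det B_0$ and $B_{12}$, and then apply the divisor bound. This gives $O(Y^\eps\cdot uQ^2m^{-2}\cdot\rho Qm^{-1})$ blocks. If $B_{11}B_{22}=0$, choosing the other two entries gives $O(Qm^{-1}\cdot\rho Q\lambda_2\lambda_1^{-1}m^{-1})$ blocks. Therefore
\[
\sum_{a,B_0}m/\rho\ll Y^\eps\big(uQ^3+Q^2\lambda_2/\lambda_1\big).
\]
Combining this with Steps 2 and 3, the number of pairs $(g,M)$ in our dyadic ranges is
\[
\ll Y^{5+\eps}ut^{-2}\lambda_1\lambda_2+Y^{4+\eps}\lambda_2/\lambda_1.
\]
The result follows from~\eqref{eq-depth} and the bounds $ut^{-2}\ll u^{1/2}t^{-2}=(|a|/Y)^{1/2}$ and $\lambda_2\ll1$.
\end{proof}

\section{The tail estimate}\label{sec-tail}

In this section, we cover the special matrices by lattices (\S\ref{sec-cover}), apply a geometric sieve in each lattice (\S\ref{sec-geo}), and deduce the tail estimate (\S\ref{sec-heck}). Let $\eta>0$ be a sufficiently small absolute constant, and put
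\[
P=Y^{\sqrt\eta},\qquad W=Y^{1/12},\qquad\cC=\{B\in\Sym_4(\R):\|B\|\le Y^{1+3\eta}\}.
\]
Constants in exponents $O(\eta)$ are absolute. Thus $Y^{O(\eta)}/P\ll Y^{-\eta}$.

\subsection{Covering the special matrices by lattices}\label{sec-cover}

Write $a=a_1a_2$, where $a_1$ is the product of the primes outside $S$ that divide $a$ exactly once. We call $a$ {\bf typical} if $Y^{1-\eta}\le|a|\ll Y$ and $|a_2|\le Y^{80\eta}$. By~\eqref{eq-omega}, a model with $\lambda_1\ge Y^{-\eta}$ has $B\in\cC$ once $Y$ is large.

\begin{lemma}\label{lem-typical}
Among the pairs $(g,M)$ with $g\in\cR(Y)\cap V(\Z)$ irreducible and $M$ not distinguished, only $O(Y^{5-\eta/3})$ have $a$ not typical or $\lambda_1<Y^{-\eta}$.
\end{lemma}

\begin{proof}
Proposition~\ref{prop-cusp} handles the cases $|a|<Y^{1-\eta}$ and $\lambda_1<Y^{-\eta}$. There remain $O(Y^{1-40\eta+\eps})$ values of $a$. For each of them, $\cC$ contains $O(\Vol(\cC)|a|^{-6+\eps})=O(Y^{4+36\eta+\eps})$ special matrices, since specialness is periodic modulo $a$.
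\end{proof}

Fix a typical $a$. For $v\in\mathbb P^3(\Z/a_1\Z)$, let
\[
\Lambda_v=\Z\,vv^t+a_1\Sym_4(\Z),
\]
a lattice of index $a_1^9$. Every special matrix lies in some $\Lambda_v$. Each $\Lambda_v$ has $O(\Vol(\cC)/a_1^9)$ points in $\cC$, and the sum of these bounds over $v$ is $O(Y^{4+O(\eta)})$.

Call $v$ {\bf balanced} if no nonzero integral quadratic form with coefficients at most $W$ in absolute value vanishes at $v$ modulo $a_1$. Each such form vanishes at $O(Wa_1^{2+\eps})$ points. So the proportion of unbalanced $v$ is $O(W^{11}a_1^{-1+\eps})=O(Y^{O(\eta)}/W)$.

The dual of $\Lambda_v$ is $a_1^{-1}$ times the lattice of quadratic forms vanishing at $v$ modulo $a_1$. By transference, for balanced $v$, a reduced basis of $\Lambda_v$ consists of vectors of length $O(Y/W)$. In the coordinates given by this basis, $\Lambda_v\cap\cC$ lies in a box of volume $O(\Vol(\cC)/a_1^9)$, all of whose sides are at least $W$.

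\subsection{The geometric sieve}\label{sec-geo}

We need Ekedahl's sieve with uniformity in the coefficients.

\begin{lemma}\label{lem-ekedahl}
Let $\mathcal F\subset\Z[x_1,\dots,x_n]$ be a set of $O(1)$ polynomials, of degree $O(1)$ and with coefficients $Y^{O(1)}$, having no nonconstant common factor. Consider a box of points of size $Y^{O(1)}$, all of whose sides are at least $W$. The proportion of its integer points at which some prime $p>P$ divides all the values of $\mathcal F$, but not all the coefficients, is $O(\log Y/P)$.
\end{lemma}

\begin{proof}
We induct on $n$; the case $n=0$ is vacuous. Write $x=(x',x_n)$. By Gauss's lemma and Cramer's rule, the ideal generated by $\mathcal F$ contains a nonzero $D\in\Z[x']$ of degree $O(1)$ with coefficients $Y^{O(1)}$. The proportion of $x'$ with $D(x')=0$ is $O(1/W)$. For any other $x'$, there are $O(\log Y)$ possible primes $p$, namely those dividing $D(x')$.

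If some member of $\mathcal F$ specializes at $x'$ to a nonzero polynomial modulo $p$, then the proportion of admissible $x_n$ is $O(1/p+1/W)$. Otherwise $p$ divides the values at $x'$ of the coefficients of all the members of $\mathcal F$, viewed as polynomials in $x_n$. The induction hypothesis applies to this set of coefficients.
\end{proof}

An operator on a vector space is {\bf cyclic} if its minimal and characteristic polynomials agree. We call a form $g$ {\bf exceptional} if one of the following holds:
\begin{itemize}
\item[(i)] it is not separable with Galois group $S_4$;
\item[(ii)] some prime $p>P$ divides both $a$ and $\Delta(g)$; or
\item[(iii)] for some prime $p>P$ with $p\nmid a$, it has at most two distinct roots modulo $p$.
\end{itemize}
Given $a$ and $A$, we call a special matrix $B$ {\bf exceptional} if its form $g$ is exceptional, or if
\begin{itemize}
\item[(iv)] for some prime $p>P$ with $p\nmid a$, the operator $T$ is not cyclic modulo $p$.
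\end{itemize}

\begin{proposition}\label{prop-exc}
Let $a$ be typical, and let $A$ be one of the matrices of \S\ref{sec-red}. The number of exceptional special $B\in\cC$ is $O(Y^{4+O(\eta)}/P)$. The same bound holds for the number of exceptional $g\in\cR(Y)\cap V(\Z)$ with leading coefficient $a$.
\end{proposition}

\begin{proof}
By \S\ref{sec-cover}, it suffices to treat balanced $v$, and to show that the exceptional points make up a proportion $O(Y^\eps/P)$ of the boxes, on average over $v$. For a prime $p\nmid a$, the lattice $\Lambda_v$ surjects onto $\Sym_4(\F_p)$.

(i) Let $p\nmid a$ with $p\notin S$. Each separable monic quartic over $\F_p$ is the characteristic polynomial of exactly $\#\SO_A(\F_p)$ self-adjoint operators, because half of the classes $\alpha$ give the right determinant. So each of the factorization types $(4)$ and $(3,1)$ occurs for a proportion $\gg1$ of the $B$ modulo $p$. If both types occur for $g$, its Galois group is $S_4$. By the large sieve~\cite{Gal} with the primes $p\le W^{1/2}$, the proportion of the box that avoids one of the types is $O(W^{-1/2}\log Y)$.

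(ii) There are $O(\log Y)$ primes to consider, and each divides $a_1$. For such a prime $p$, discard the $v$ with $v^tA^{-1}v\equiv0\pmod p$; their proportion is $O(1/p)$. On $\Lambda_v$, the coefficients of $g$ are $p$-integral polynomials in the coordinates. We claim that $\Delta(g)$ is a nonzero polynomial modulo $p$. Indeed, over an unramified extension of $\Z_p$, take $T$ to be the orthogonal sum of the identity on the line through $A^{-1}v$ and of $pT'$, where $T'$ has distinct eigenvalues modulo $p$. Then $\Delta(g)=a^{-6}\operatorname{disc}(T)$ is a unit. Hence $p\mid\Delta(g)$ on a proportion $O(1/p+1/W)$ of the box.

(iii) Apply Lemma~\ref{lem-ekedahl} to the Hankel determinants $\det(\operatorname{tr}T^{i+j})_{0\le i,j\le k}$ for $k=2$ and $k=3$, after clearing denominators. Both vanish when $T$ has at most two distinct eigenvalues. They are homogeneous, and they are coprime because their restrictions to diagonal matrices (in an orthonormal basis over $\C$) are coprime.

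(iv) Apply Lemma~\ref{lem-ekedahl} to the $4\times4$ minors of the $4\times16$ matrix with rows $1,T,T^2,T^3$. They vanish exactly when $T-x$ has rank at most $2$ for some scalar $x$. This locus has dimension $7+1=8$ in the $10$-dimensional space of self-adjoint operators, so the minors have no common factor.

In (iii) and (iv), the polynomials do not all vanish identically modulo $p$, since self-adjoint operators with distinct eigenvalues exist over $\overline{\F}_p$.

For the last assertion, the coefficients $(b,c,d,e)$ lie in a cube of side $O(Y^{1+\eta})$. Arguments (i)--(iii) apply directly to this cube, since $\Delta$ is a nonzero polynomial in $(b,c,d,e)$ modulo every prime $p>3$.
\end{proof}

\subsection{An application of Hecke's theorem}\label{sec-heck}

Fix acceptable data. Let $\cG$ be the set of non-exceptional $g\in\cR(Y)\cap V(\Z)$ such that $a$ is typical, $\phi_p(g)>0$ for all $p\le P$, and $p^2\mid\Delta(g)$ for some prime $p>P$.

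\begin{theorem}\label{thm-tail}
We have $\displaystyle\sum_{g\in\cG}\#L_g(S,2)\ll Y^{5-\eta/3}$.
\end{theorem}

\begin{proof}
Let $g\in\cG$. If $p>P$ divides $\Delta(g)$, then $p\nmid a$ and $g$ has exactly three distinct roots modulo $p$. In particular it has a simple root, so $L$ is not overramified at $p$. By (A1), it is not overramified at the primes $p\le P$ outside $S$ either. By Lemma~\ref{lem-hecke}(a), it therefore suffices to count the non-distinguished maximal models of the forms in $\cG$.

Choose $p>P$ with $p^2\mid\Delta(g)$. The ring $R_g\otimes\Z_p=\Z_p[T]$ is the product of an \'etale ring and a quadratic ring. The latter has discriminant divisible by $p^2$, so it is not maximal. Let $M$ be a maximal model. If $T$ were cyclic on $M/pM$, then $M\otimes\Z_p$ would be free of rank one over $\Z_p[T]$, and so could not be stable under $\cO_L$. Thus the matrix $B$ of $M$ is exceptional of type (iv).

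The models with $\lambda_1<Y^{-\eta}$ are bounded by Lemma~\ref{lem-typical}. The others have $B\in\cC$, so there are $O(Y^{5+O(\eta)}/P)$ of them by Proposition~\ref{prop-exc}.
\end{proof}

\section{The proof of Theorem~\ref{thm-quartic}}\label{sec-proof}

In this section, we express the sum~\eqref{eq-two} as a weighted count of matrices (\S\ref{sec-weights}), compute its expected value (\S\ref{sec-mass}), carry out the sieve (\S\ref{sec-sieve}), and sum over $a$ (\S\ref{sec-sum}).

Let $\cR_a(Y)\subset\R^4$ be the slice of $\cR(Y)$ with leading coefficient $a$. Put
\[
\nu_p(a)=\int_{\Z_p^4}\phi_p\,db\,dc\,dd\,de,\qquad\nu(a)=\prod_p\nu_p(a).
\]
For $p\notin S$ we have $\nu_p(a)=1-O(\gcd(p,a)/p^2)$.

\subsection{A weighted count of matrices}\label{sec-weights}

Let $A$ run over the matrices in the finite set of \S\ref{sec-red} that are split over $\Q$. The norm of \S\ref{sec-red} makes sense for every real $B$ with $\Delta(g)\neq0$. Define $w(B)=w_{a,A}(B)$ to be the reciprocal of the number of reduced bases of $\Z^4$ if all of the following hold: the standard basis is reduced, $\lambda_1\ge Y^{-\eta}$, $g\in\cR(Y)$, and $\alpha$ has sign pattern $s$. Put $w(B)=0$ otherwise. Then $w$ is supported in $\cC$. It is a bounded combination of indicators of semialgebraic sets of bounded complexity.

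Put $\psi=\prod_p\psi_p$. A model has two automorphisms, so the pairs $(A,B)$ representing it have total weight $1/2$ when they meet the conditions above. We claim that
\begin{equation}\label{eq-weighted}
\sum_g\phi(g)n_s(g)=2\sum_{a\text{ typical}}\sum_A\sum_{B\in\Sym_4(\Z)}w(B)\psi(B)+O(Y^{5-\eta/3}).
\end{equation}
By Lemma~\ref{lem-typical} and Proposition~\ref{prop-exc}(i), we need only show that the distinguished models contribute negligibly to the right side.

Such a model has $\alpha\in\Q(S,2)$, so there are $O(1)$ of them for each $g$. The index $n$ of $R_g$ in $\cO_L$ is bounded, by (A1) and (A2). Taking $\alpha$ to be a squarefree integer, we have $n\cO_L\subset M_\alpha$, since $n\cO_L\subset M_0$. Thus $\lambda_1^2\ll\sum_j|g'(\theta_j)|^{-1}$. Now $\Delta=a^2\prod_jg'(\theta_j)$, and $g'(\theta_j)\ll Y^{1+O(\eta)}$ for typical $a$. So if $|\Delta|\ge Y^{11/2}$, then $\lambda_1\ll Y^{-1/4+O(\eta)}$ and $w=0$. Finally, $\Delta$ is a cubic in $e$ with leading coefficient $256a^3$. So only $O(Y^{5-1/6+O(\eta)})$ of our forms have $|\Delta|<Y^{11/2}$. This proves~\eqref{eq-weighted}.

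\subsection{The mass formula}\label{sec-mass}

\begin{lemma}\label{lem-mass}
For typical $a$, we have
\[
2\sum_A\int w(B)\,dB\prod_p\int\psi_p(B)\,dB=2^{r-2}\Big(\prod_{p\in S}\cM_p\Big)\nu(a)\Vol(\cR_a(Y))\big(1+O(Y^{-\eta})\big).
\]
Moreover, $\int\psi_p=(1-p^{-2})^2|a|_p^6\,\nu_p(a)$ for all $p$ outside a fixed finite set.
\end{lemma}

\begin{proof}
Regard all our lattices $M$ as lying in one split space $\Q^4$, with orthogonal group $G$. Fix rational invariant volume forms $d\gamma$ on $G$ and $dT$ on the self-adjoint operators. By the product formula, we may replace $dB$ by $dT$ at all places simultaneously.

Let $\chi$ denote the characteristic polynomial of $T$. Contracting $dT$ with a basis of $\operatorname{Lie}G$ gives a multiple $\mathcal J(T)\,d\chi$ of the pullback of the standard form $d\chi$. The function $\mathcal J$ is regular wherever $T$ is cyclic, hence outside codimension two. It is homogeneous of degree $6-(0+1+2+3)=0$. So it is a rational constant, which is nonzero because the generic stabilizer is finite. Over each completion of $\Q$, we therefore have
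\[
\int\Phi\,dT=|\mathcal Ja^6|\int\sum_\alpha\frac1{\#\mu_2(L_g)}\int_G\Phi(\gamma T_{g,\alpha}\gamma^{-1})\,d\gamma\ db\,dc\,dd\,de.
\]
Here $\alpha$ runs over the classes with split form, and $T_{g,\alpha}$ represents the corresponding orbit.

At a prime $p$, with $M_p=M\otimes\Z_p$, this gives
\[
\int\psi_p\,dT=|\mathcal Ja^6|_p\cdot\tfrac12\Vol(\Aut M_p)\int\phi_p(g)\,\frac{2\,\#\{\alpha\in\cA_p(g):M_\alpha\simeq M_p\}}{\#\mu_2(L_g)}\,db\,dc\,dd\,de.
\]
The second assertion follows, since the split group $\SO_4(\Z_p)$ has volume $(1-p^{-2})^2$. Summing the last integral over the isometry classes $M_p$ gives $\cM_p\nu_p(a)$.

At infinity, sum $w$ over the matrices $A$ that represent $M$. Without the condition $\lambda_1\ge Y^{-\eta}$, this sum would be the weight function of a fundamental domain for $\Aut M$. The condition removes a set of volume $O(Y^{-\eta})$ from $\Aut M\backslash G(\R)$, as one sees from Siegel sets for $\mathrm{SL}_2\times\mathrm{SL}_2$. Since $\#\mu_2(L_g\otimes\R)=2^{4-r}$, the real integral is
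\[
|\mathcal Ja^6|\,2^{r-4}\Vol(\Aut M\backslash G(\R))\Vol(\cR_a(Y))\big(1+O(Y^{-\eta})\big).
\]

Every $M_p$ has an automorphism of determinant $-1$, and $\SO_4$ has Tamagawa number $2$~\cite{Weil}. Hence, for each genus,
\[
\sum_{M\text{ in the genus}}\Vol(\Aut M\backslash G(\R))\prod_p\tfrac12\Vol(\Aut M_p)=2.
\]
The genera correspond to the choices of the classes $M_p$ for $p\in S$. Summing over them and using the product formula for $\mathcal Ja^6$ proves the lemma.
\end{proof}

\subsection{The sieve}\label{sec-sieve}

Fix $A$ and a typical $a$. For $p\mid a_1$, let $\kappa_p$ be the indicator of the matrices of rank exactly one modulo $p$. For $p\nmid a_1$, let $\kappa_p=1$. Put $\kappa=\prod_p\kappa_p$.

If $p\mid a_1$ and $\psi_p(B)\neq0$, then the lattice is free over $R_g\otimes\Z_p$. As $\zeta_1\notin pR_g$, we then have $\kappa_p(B)=1$. So for $p\notin S$ with $p\nmid a_2$, we may write $\psi_p=\kappa_p(1-\beta_p)$, where $\beta_p=\kappa_p(1-\phi_p(g))$ is periodic modulo $p^5$. Since $\int\kappa_p=p^{-6}(1-p^{-4})$ for $p\mid a_1$, Lemma~\ref{lem-mass} gives
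\begin{equation}\label{eq-beta}
\int\beta_p\ll\frac{\gcd(p,a)}{p^2}\int\kappa_p.
\end{equation}
Let $\psi_0$ be the product of the $\psi_p$ over the primes in $S$ or dividing $a_2$. By (A3), it has period $O(Y^{O(\eta)})$. Put
\[
\psi'=\psi_0\,\kappa\prod_{p\le P,\ p\notin S,\ p\nmid a_2}(1-\beta_p).
\]

We first show that $\psi$ may be replaced by $\psi'$ in~\eqref{eq-weighted}, with an error $O(Y^{5-\eta/4})$. The exceptional $B$ are handled by Proposition~\ref{prop-exc}. Suppose that $B$ is not exceptional, $w(B)\neq0$, and $\psi'(B)\ne\psi(B)$. Then $g\in\cG$, and $B$ defines a model that is maximal at the primes in $S$. This model is locally free over $R_g$ at every other prime. Indeed, $R_g$ is maximal at the primes $p\le P$ outside $S$ and at the primes $p>P$ dividing $a$, and $T$ is cyclic modulo all remaining primes. The claim now follows from Lemma~\ref{lem-hecke}(b) and Theorem~\ref{thm-tail}.

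Next, let $\xi$ be a function of period $q\le W^{1/2}$ with $|\xi|\le1$. We claim that
\begin{equation}\label{eq-equi}
\sum_Bw(B)\xi(B)\kappa(B)=\int w\,dB\cdot\operatorname{mean}(\xi\kappa)+O(Y^{4+O(\eta)}W^{-1/2}).
\end{equation}
We use the identity
\[
\kappa=\sum_v\sum_{m\mid a_1}\mu(m)\mathbf 1_{\Lambda_{v,m}},\qquad\Lambda_{v,m}=\Lambda_v\cap m\Sym_4(\Z).
\]
The lattice $\Lambda_{v,m}$ has index $a_1^9m$ and contains $a_1\Sym_4(\Z)$. So its contribution to either side of~\eqref{eq-equi} is $O(\Vol(\cC)/(a_1^9m))$. This suffices if $v$ is unbalanced or $m>W^{1/2}$.

Otherwise, split $\Lambda_{v,m}$ into cosets of $\Lambda_{v,m}\cap q\Sym_4(\Z)$. This sublattice contains $mq\Lambda_v$, so its successive minima are $O(mqY/W)$. Davenport's lemma~\cite{Dav} says that the number of integer points in a bounded semialgebraic set is its volume, up to a constant times $1$ plus the volumes of its coordinate projections; the constant depends only on the complexity. We apply it to each coset in a reduced basis. The total error for $\Lambda_{v,m}$ is $O(\Vol(\cC)a_1^{-9}q/W)$, and summing over $v$ and $m$ proves~\eqref{eq-equi}.

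For squarefree $m$ composed of primes $p\le P$ with $p\notin S$ and $p\nmid a_2$, put $\beta_m=\prod_{p\mid m}\beta_p$. If $\beta_m(B)\neq0$, then $m^2\mid\Delta(g)$. Any such $m>P$ has a divisor in $(P,P^2]$. So on the support of $w$ we have
\[
\psi'=\psi_0\kappa\Big(\sum_{m\le P}\mu(m)\beta_m+O\Big(Y^\eps\sum_{P<m\le P^2}\beta_m\Big)\Big).
\]
The periods of the functions $\psi_0\beta_m$ are $O(Y^{O(\sqrt\eta)})$, so~\eqref{eq-equi} applies to each term. By~\eqref{eq-beta} and the bound $\sum_{m>P}\gcd(m,a)m^{-2+\eps}\ll Y^{2\eps}/P$, we obtain
\[
\sum_Bw(B)\psi'(B)=\int w\,dB\prod_p\int\psi_p+O(Y^{4+O(\eta)}/P).
\]
Together with~\eqref{eq-weighted} and Lemma~\ref{lem-mass}, this yields
\begin{equation}\label{eq-almost}
\sum_g\phi(g)n_s(g)=2^{r-2}\Big(\prod_{p\in S}\cM_p\Big)\big(1+O(Y^{-\eta})\big)\sum_{a\text{ typical}}\nu(a)\Vol(\cR_a(Y))+O(Y^{5-\eta/4}).
\end{equation}

The same sieve applies to $(b,c,d,e)\in\Z^4$, with $\phi_p$ in place of $\psi_p$ and with Davenport's lemma in place of~\eqref{eq-equi}. Its tail consists of exceptional forms and elements of $\cG$, which are bounded by Proposition~\ref{prop-exc} and Theorem~\ref{thm-tail}. Each irreducible $g$ with $\phi(g)>0$ has a non-distinguished model, by Lemma~\ref{lem-hecke}(a), so Lemma~\ref{lem-typical} disposes of the non-typical $a$. Therefore
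\begin{equation}\label{eq-almost1}
\sum_g\phi(g)=\sum_{a\text{ typical}}\nu(a)\Vol(\cR_a(Y))+O(Y^{5-\eta/4}).
\end{equation}

\subsection{The sum over leading coefficients}\label{sec-sum}

It remains to show that
\begin{equation}\label{eq-last}
\sum_{a\text{ typical}}\nu(a)\Vol(\cR_a(Y))=\nu\Vol(\cR(Y))+O(Y^{5-\eta/3}).
\end{equation}
For $|a|\ge Y^{1-\eta}$, the slice $\cR_a(Y)$ lies in a fixed box of volume $O(Y^{4+3\eta})$. So we may extend the sum to all such $a$. For each point of the box, $a$ then ranges over $O(1)$ intervals.

Expand $\prod_{p\notin S}\nu_p(a)$ as $\sum_m\mu(m)\prod_{p\mid m}(1-\nu_p(a))$, and truncate at $m\le Y^{1/10}$. The $m$th term has period $m^2$. Hence the sum of $\nu(a)$ over an interval of length $N\ll Y$ is $\nu N+O(Y^{9/10+\eps})$. This gives~\eqref{eq-last} with $\cR(Y)$ replaced by its part where $|a|\ge Y^{1-\eta}$.

Consider the remaining part, with $t$ in a dyadic range. It has $\gg t^2$ disjoint translates under $x\mapsto x+ky$ inside the box~\eqref{eq-box}. So its volume is $O(Y^4t^2\min\{Y^{1-\eta},Yt^{-4}\})$, and the sum of these bounds over the ranges is $O(Y^{5-\eta/2})$. This proves~\eqref{eq-last}. Theorem~\ref{thm-quartic} follows from~\eqref{eq-almost}, \eqref{eq-almost1}, and~\eqref{eq-last}. \hfill$\Box$

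\section{From quartic fields to second moments}\label{sec-final}

In this section, we compare the $2$-class groups of a quartic field and of its resolvent (\S\ref{sec-coh}). We then deduce Theorems~\ref{thm-main} and~\ref{thm-selmer} (\S\ref{sec-pfmain} and \S\ref{sec-pfsel}).

\subsection{Quartic fields and their resolvents}\label{sec-coh}

Let $g$ be separable over a field $k$ of characteristic zero. Let $\cP=\operatorname{Res}_{L/k}\mu_2$, and let $\cP_0$ be the kernel of the norm map on $\cP$. Then $\cP_0/\mu_2=E[2]$, where $E$ is the Jacobian of the curve $z^2=g(x,y)$. The sequences
\begin{equation}\label{eq-seq}
1\to\mu_2\to\cP_0\to E[2]\to1,\qquad1\to\cP_0\to\cP\to\mu_2\to1
\end{equation}
induce maps
\[
\pi\colon H^1(k,\cP_0)\to H^1(k,E[2]),\qquad\iota\colon H^1(k,\cP_0)\to L^\times/L^{\times2}.
\]
The kernel of $\pi$ is the image of $k^\times$, and the image of $\iota$ consists of the classes of square norm. The kernel of $\iota$ is generated by the coboundary of $-1$. The map $\pi$ sends this coboundary to the class $\sigma_g$ of the $E[2]$-torsor of roots of $g$.

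For a number field $F$, let $U^+(F)\subset F^\times/F^{\times2}$ be the group of classes unramified at all finite primes. Let $U(F)$ be its totally positive subgroup. By class field theory, these groups have orders $\#\Cl^+(F)[2]$ and $\#\Cl(F)[2]$. For the resolvent field $K$, they are identified with the classes in $H^1(\Q,E[2])$ that are unramified at all finite places and at all places, respectively~\cite[\S3]{BSS2}.

We use the following parametrization, which combines \cite{Heil}, \cite{Wood}, and~\cite[Theorem 2.15]{BHS}; see~\cite[\S3.2]{BSS2}. \emph{For a monogenized $S_3$-cubic field $K$ with invariants $I$ and $J$, the map $g\mapsto\sigma_g$ is a bijection from the $\PGL_2(\Z)$-orbits of irreducible $g\in V(\Z)$ with these invariants to the nontrivial elements of $U^+(K)$.} These forms have Galois group $S_4$, and $\sigma_g\in U(K)$ exactly when $g$ has a real root.

\begin{lemma}\label{lem-coh}
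For such a form $g$, we have $U^+(L)\simeq U^+(K)/\langle\sigma_g\rangle$. If $L$ is totally real, then $U(K)/\langle\sigma_g\rangle$ corresponds to the classes that are totally positive or totally negative.
\end{lemma}

\begin{proof}
Every inertia group at a finite prime fixes a root of $g$. So both sequences~\eqref{eq-seq} split over it. Let $\widetilde U\subset H^1(\Q,\cP_0)$ be the group of classes unramified at all finite primes.

The norm of a class in $U^+(L)$ is unramified at all finite primes, hence trivial. So the class lies in the image of $\iota$, and its preimages lie in $\widetilde U$ by the splitting. Thus $\iota\colon\widetilde U\to U^+(L)$ is onto, with kernel of order two.

We claim that $\pi\colon\widetilde U\to U^+(K)$ is bijective. An element of its kernel comes from a class in $\Q^\times/\Q^{\times2}$ that is unramified at all finite primes, so it is trivial. Now let $\tau\in U^+(K)$. At each prime $p$, the splitting and the fact that $\widehat\Z$ has cohomological dimension one give an unramified local lift of $\tau$. The obstruction in $\operatorname{Br}(\Q)$ to a global lift therefore vanishes at all finite primes, and so it vanishes. A global lift differs from the local lifts by classes in $\Q_p^\times/\Q_p^{\times2}$, almost all of them unramified. Some element of $\Q^\times$ agrees with all of these on inertia, and multiplying by it puts the lift in $\widetilde U$. This proves the claim, and hence the isomorphism.

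If $L$ is totally real, then the kernel of $\pi$ over $\R$ consists of the two constant sign patterns.
\end{proof}

\subsection{The proof of Theorem~\ref{thm-main}}\label{sec-pfmain}

Suppose first that $\Sigma$ is standard. Let $S$ contain $2$, $3$, and the primes at which $\Sigma_p$ is not one of the two standard sets. Let $\phi_p$ be the indicator of the condition $f_g\in\Sigma_p$, and let $\cA_p(g)$ consist of the unramified classes of square norm. Then (A1) holds. Since some ramification index is odd, $\cM_p=1$ for every $p$.

We check that these classes give split forms. For odd $p$, the form is unimodular with square determinant, so it is split. For $p=2$, the unramified classes are those of the units $\alpha\equiv1\pmod4$. For these, $\langle\,,\rangle_\alpha$ and $\langle\,,\rangle_1$ agree modulo $4$ on $M_0$. Add an orthogonal summand $\langle1\rangle$ to both, and diagonalize the second over $\Z_2$. The Gram--Schmidt process in the same basis diagonalizes the first, with the same entries modulo $4$. Hilbert symbols of $2$-adic units depend only on their residues modulo $4$, so the two forms have the same Hasse invariant. Their determinants agree modulo squares, so they are isometric over $\Q_2$. This gives (A2).

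For (A3), we may assume that $A$ is unimodular at $p$ with square determinant, as otherwise $\psi_p=0$. Then $\psi_p(B)=1$ means that $B$ is special, that $f_g\in\Sigma_p$, and, if $p=2$, that $\alpha$ is unramified. The last condition says that $M/4M\simeq M_0/4M_0$ as $R_g$-modules with a bilinear form. The coefficients of $g$ and the matrices of the $\zeta_i$ are polynomials in $T$ divided by at most $a^3$, so (A3) holds.

The classes lying in $\cA_p(g)$ for all $p$ are the elements of $U^+(L)$. Their forms are split at all finite primes, so their sign patterns are split. Only the trivial class is distinguished, because $L$ is nowhere overramified. By Lemma~\ref{lem-coh},
\[
h^+(K)=2\Big(1+\sum_sn_s(g)\Big).
\]
If $r=0$, then $h(K)$ is given by the same formula with $s$ restricted to the two constant patterns. Theorem~\ref{thm-quartic} therefore gives the following averages over $g$, each with a power-saving error.
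\[
\begin{array}{c|c|c|c}
r&\text{number of }g\text{ above }K&\text{average of }h^+(K)&\text{average of }h(K)\\\hline
0&h-1&2(1+\frac64)=5&2(1+\frac24)=3\\
1&h-1&2(1+\frac22)=4&4\\
2&h^+-h&2(1+1)=4&
\end{array}
\]
Here $K$ is complex for $r=1$, and totally real otherwise.

We also have $\#F_\Sigma^\pm(X)=c^\pm Y^5+O(Y^{5-\delta})$ with $c^\pm>0$. This follows from the usual truncated sieve, once we know that only $O(Y^5/P+Y^{4+\eps})$ pairs $(I,J)$ have $0\ne\Delta\equiv0\pmod{p^2}$ for some $p>P$. For $p\le Y^2$, this is seen by fixing $I$ and counting $J$ modulo $p^2$, the case $p\mid I$ being immediate. For $p>Y^2$, write $4I^3=J^2+mp^2$ with $m\ll Y^2$, and note that each pair $(I,m)$ with $I\neq0$ gives $O(Y^\eps)$ solutions $(J,p)$. The cubics that do not have group $S_3$ number $O(Y^{3+\eps})$.

By~\eqref{eq-one}, the averages in Theorem~\ref{thm-first} therefore hold with a power-saving error. In particular, the average number of $g$ above $K$ is $1/2$, $1$, and $1$ for $r=0$, $1$, and $2$. In the totally real case we write
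\[
h^2=h+(h-1)h,\qquad hh^+=h^++(h-1)h^+,\qquad(h^+)^2=hh^++(h^+-h)h^+.
\]
By the table, their averages are
\[
\tfrac32+\tfrac12\cdot3=3,\qquad\tfrac52+\tfrac12\cdot5=5,\qquad5+1\cdot4=9.
\]
In the complex case, the average of $h^2$ is $2+1\cdot4=6$. This proves the theorem for standard $\Sigma$.

A general large $\Sigma$ lies between two standard collections that agree with it at all primes $p\le N$. The ratio of their densities is $1+O(1/N)$. Our summands are nonnegative, so letting $N\to\infty$ completes the proof. \hfill$\Box$

\subsection{The proof of Theorem~\ref{thm-selmer}}\label{sec-pfsel}

The upper limit of the average is at most $15$, by~\cite[Theorem 1.1]{BSS1}. Let $\cE$ be the family of elliptic curves whose discriminant has valuation at most $1$ at the primes outside $S$, and at most $j$ at the primes in $S$. Its density tends to $1$ as $S$ and $j$ grow. So it suffices to show that the lower limit of the average over $\cE$ is at least $15$.

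We use the following results of Bhargava and Shankar~\cite[\S3]{BS}. The average of $\#\Sel_2(E)$ over $\cE$ is $3$. The elements of $\Sel_2(E)$ correspond to the $\PGL_2(\Q)$-classes of locally soluble $g\in V(\Z)$ with invariants $2^4I(E)$ and $2^6J(E)$. There are locally constant weights $\phi_p$, supported on the $\Q_p$-soluble forms, for which $\phi$ has total weight $1$ on the integral orbits in each such class with Galois group $S_4$. For $p\notin S$, the weight $\phi_p$ is the indicator of $p^2\nmid\Delta$. Finally, the sum of $\nu\Vol(\cR(Y))$ over the $\R$-soluble choices of $\cR$ is asymptotic to twice the number of curves in $\cE$ of the corresponding height.

Since $15=3+2\cdot6$, it suffices to show that the weighted average of $\#\Sel_2(E)$ over these $g$ has lower limit at least $6$. For each $p\in S$, we multiply $\phi_p$ by the indicator of $v_p(a)\le j'$. This is permissible for a lower bound, since it changes $\nu$ arbitrarily little as $j'\to\infty$.

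For $v\in S\cup\{\infty\}$, let $\cS_v\subset H^1(\Q_v,E[2])$ be the Kummer image, which contains $\sigma_g$. By the theory of the $x-\theta$ map~\cite{PS}, $\cS_v$ lies in the image of $\pi$. Moreover, the set $\cA_v(g)=\iota\pi^{-1}(\cS_v)$ consists of the classes
\[
\alpha=m(x-\theta)(x'-\theta),
\]
where $m\in\Q_v^\times$ and $g(x,1)$, $g(x',1)$ are nonzero squares in $\Q_v$. Such an $\alpha$ has square norm and satisfies $\langle1,1\rangle_\alpha=0$, so its form is split. The long exact sequences of~\eqref{eq-seq} give
\[
\#\ker\pi=\frac{\#(\Q_v^\times/\Q_v^{\times2})\,\#H^0(\cP_0)}{2\,\#E(\Q_v)[2]},\qquad\#\ker\iota=\frac{2\,\#H^0(\cP_0)}{\#\mu_2(L\otimes\Q_v)}.
\]
It follows that
\[
\frac{2\,\#\cA_v(g)}{\#\mu_2(L\otimes\Q_v)}=\frac{\#\cS_v}{\#E(\Q_v)[2]}\cdot\frac{\#(\Q_v^\times/\Q_v^{\times2})}2=\begin{cases}2&\text{if $v$ is an odd prime},\\8&\text{if $v=2$},\\1/2&\text{if $v=\infty$}.\end{cases}
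\]
Thus (A2) holds, with $\prod_{p\in S}\cM_p=2^{|S|+2}$. The set $\cA_\infty(g)$ consists of $2^{2-r}$ split patterns, which depend only on $r$ and the sign of $a$.

To check (A3), note that where $\Delta\ne0$, every self-adjoint operator near $T$ is conjugate, by an isometry near $1$, to an element of $\Q_p[T]$ near $T$. Also, the finitely many representatives of $\cA_p(g)$ displayed above persist under small perturbations of $g$, and their number is constant. So $\psi_p$ is locally constant on the compact set of pairs $(a,B)$ with $v_p(a)\le j'$. Hence it is periodic to a fixed modulus.

Let $n(g)$ be the number of classes $\alpha\in L^\times/L^{\times2}$ that lie in $\cA_v(g)$ at every place, where $\cA_p$ is given by (A1) for $p\notin S$. The distinguished ones are the $2^{|S|+1}$ elements of $\Q(S,2)$, which remain distinct because $L$ has no quadratic subfield. By Theorem~\ref{thm-quartic}, the average of $n(g)$ is
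\[
2^{|S|+1}+2^{2-r}\cdot2^{r-2}\cdot2^{|S|+2}=6\cdot2^{|S|}.
\]

Each such $\alpha$ has square norm, and so gives a class $\tau\in H^1(\Q,E[2])/\langle\sigma_g\rangle$. This class is soluble at the places in $S\cup\{\infty\}$. At the other primes it is unramified, as in the proof of Lemma~\ref{lem-coh}. It is therefore soluble there too, since those primes are odd and have Tamagawa number $1$ (see~\cite{Sch}). Two classes $\alpha$ giving the same $\tau$ differ by an element of $\Q(S,2)$. Hence
\[
n(g)\le2^{|S|+1}\cdot\tfrac12\#\Sel_2(E).
\]
So the weighted average of $\#\Sel_2(E)$ has lower limit at least $6$, as required. \hfill$\Box$

\begin{thebibliography}{99}
\small
\bibitem{Bq} M.~Bhargava, The density of discriminants of quartic rings and fields, \emph{Ann. of Math.} 162 (2005).
\bibitem{Bgeo} M.~Bhargava, The geometric sieve and the density of squarefree values of invariant polynomials, arXiv:1402.0031.
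\bibitem{BG} M.~Bhargava and B.~H.~Gross, The average size of the 2-Selmer group of Jacobians of hyperelliptic curves having a rational Weierstrass point, arXiv:1208.1007.
\bibitem{BHS} M.~Bhargava, J.~Hanke, and A.~Shankar, The mean number of 2-torsion elements in the class groups of $n$-monogenized cubic fields, arXiv:2010.15744.
\bibitem{BS} M.~Bhargava and A.~Shankar, Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves, \emph{Ann. of Math.} 181 (2015).
\bibitem{BSS1} M.~Bhargava, A.~Shankar, and A.~Swaminathan, The second moment of the size of the 2-Selmer group of elliptic curves, arXiv:2110.09063.
\bibitem{BSS2} M.~Bhargava, A.~Shankar, and A.~Swaminathan, The second moment of the size of the 2-class group of monogenized cubic fields, arXiv:2506.05539.
\bibitem{Dav} H.~Davenport, On a principle of Lipschitz, \emph{J. London Math. Soc.} 26 (1951); corrigendum, 39 (1964).
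\bibitem{Ek} T.~Ekedahl, An infinite version of the Chinese remainder theorem, \emph{Comment. Math. Univ. St. Paul.} 40 (1991).
\bibitem{Gal} P.~X.~Gallagher, The large sieve and probabilistic Galois theory, \emph{Proc. Sympos. Pure Math.} 24 (1973).
\bibitem{Hecke} E.~Hecke, \emph{Lectures on the theory of algebraic numbers}, Springer, 1981.
\bibitem{Heil} H.~Heilbronn, On the 2-classgroup of cubic fields, in \emph{Studies in Pure Mathematics}, Academic Press, 1971.
\bibitem{PR} B.~Poonen and E.~Rains, Random maximal isotropic subspaces and Selmer groups, \emph{J. Amer. Math. Soc.} 25 (2012).
\bibitem{PS} B.~Poonen and E.~F.~Schaefer, Explicit descent for Jacobians of cyclic covers of the projective line, \emph{J. Reine Angew. Math.} 488 (1997).
\bibitem{Sch} E.~F.~Schaefer, Class groups and Selmer groups, \emph{J. Number Theory} 56 (1996).
\bibitem{ST} A.~Shankar and T.~Taniguchi, Secondary terms in the first moment of $|\Sel_2(E)|$, arXiv:2412.00995.
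\bibitem{SS} A.~Shnidman and A.~Siad, Hecke reciprocity and class groups, arXiv:2506.13749.
\bibitem{Siegel} C.~L.~Siegel, Einheiten quadratischer Formen, \emph{Abh. Math. Sem. Hansischen Univ.} 13 (1940).
\bibitem{Swa} A.~Swaminathan, A new parametrization for ideal classes in rings defined by binary forms, and applications, arXiv:2011.13578.
\bibitem{Weil} A.~Weil, \emph{Adeles and algebraic groups}, Birkh\"auser, 1982.
\bibitem{Wood} M.~M.~Wood, Quartic rings associated to binary quartic forms, \emph{Int. Math. Res. Not.} (2012).
\end{thebibliography}

\end{document}
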